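# Beating the factor 2 for open shop scheduling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(2-\delta)$-approximation for the makespan of a nonpreemptive open shop. The number of machines is part of the input, and $\delta>0$ is an absolute constant. The best ratio previously known was the factor 2 of the greedy algorithm, published in 1982. We also show that the trivial lower bound is asymptotically attained when all operations are short compared with it, for any numbers of jobs and machines.

## 1. Introduction

In the open shop problem $O\|C_{\max}$, job $j$ must be processed on machine $i$ for time $p_{ij}\ge0$, without interruption. A job may visit the machines in any order. No job or machine takes part in two operations at once, and the goal is to minimize the makespan.

Let $\Lambda$ be the maximum of all machine loads and job lengths, and let $p_{\max}=\max p_{ij}$. Then $\mathrm{OPT}\ge\Lambda$, and $\Lambda$ is the optimum when preemption is allowed [8].

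**Previous results.**

- Racsmány's greedy algorithm, reported by Bárány and Fiala [1], has makespan at most $2\Lambda$.
- No ratio below $5/4$ is achievable unless P = NP (Williamson et al. [13]).
- For a fixed number $m$ of machines there is an approximation scheme (Sevastianov and Woeginger [12]).
- If the maximum machine load is at least $23\,m\,p_{\max}$, makespan $\Lambda$ is attainable (Cherniavskii et al. [3], improving on Fiala [6]).

The approximability of $O\|C_{\max}$ is one of the ten open problems of Schuurman and Woeginger [11]. Woeginger's survey [14] asks again for a ratio below 2, and asks whether $\mathrm{OPT}\le\frac32\Lambda$ always holds. To my knowledge, no bound $\mathrm{OPT}\le c\Lambda$ with a constant $c<2$ was known, even nonconstructively.

**New results.**

**Theorem 1.** *There is an absolute constant $\delta>0$ and a deterministic polynomial-time algorithm that schedules every open shop instance with makespan at most $(2-\delta)\Lambda$.*

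**Theorem 2.** *A deterministic polynomial-time algorithm achieves makespan $\bigl(1+O((p_{\max}/\Lambda)^{1/102})\bigr)\Lambda$. The implied constant is absolute; in particular, it does not depend on $m$.*

The constant $\delta$ is extremely small, and I have not optimized it. The $\frac32\Lambda$ question remains open.

**The idea.** Our construction has parallels in the analysis of deadlocks in open shops by Eggermont, Schrijver and Woeginger [5], which does not consider makespan. Two of its ideas resemble steps of ours.

1. *Time reversal* [5, Lemma 4.2]. The past of a state is the future of a reversed state. So one can prescribe the middle of a run and complete it in both directions.
2. *Filling a closed set* [5, Section 7]. To build a state in which a whole set of machines is occupied, clean a fractional assignment until it is closed, and then apply Hall's theorem.

We create congestion on purpose. Greedy loses a factor 2 only when some job and some machine are almost never busy simultaneously. We construct a short stretch of time, mostly in the middle of the schedule, in which *every* job and machine is busy for more than half of the time. We then run greedy forwards and backwards from it. The middle is useful because a long operation can stick out on either side, leaving the other side free for short operations.

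## 2. Tools

An instance is a simple bipartite graph on the set $V$ of jobs and machines. Its edges are the operations, with lengths $p_e>0$. For edge weights $x$, write $x(v)=\sum_{e\ni v}x_e$. Nonnegative weights form a *fractional matching* if $x(v)\le1$ for all $v$.

A *partial schedule* assigns intervals of length $p_e$ to some of the edges, so that the intervals of adjacent edges have disjoint interiors. A vertex is *busy* during the intervals of its edges. "One can find" means in deterministic polynomial time.

We use three standard consequences of flow integrality and König's edge-colouring theorem in bipartite graphs.

- **(M1)** Nonnegative edge weights can be rounded to integers so that every edge weight and every vertex sum goes to its floor or ceiling.
- **(M2)** The support of a fractional matching $x$ contains a matching that covers all $v$ with $x(v)=1$.
- **(M3)** If $0\le y_e\le1$ and $y(v)\le k$ for an integer $k$, there are $k$ disjoint matchings such that each $v$ is covered by at least $\lfloor y(v)\rfloor$ of them.

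We also use the deterministic local lemma of Chandrasekaran, Goyal and Haeupler [2, Theorem 5]. Suppose that bad events $B$ are determined by independent finite random variables. Given numbers $X(B)\in(0,\frac12]$, put $X'(B)=X(B)\prod(1-X(B'))$, the product being over the other events $B'$ that share a variable with $B$. If $\Pr(B)\le X'(B)^{3/2}$ for all $B$, then an outcome avoiding all bad events can be found deterministically. The time is polynomial in the numbers of variables and events, the domain sizes, $\max_B 1/X'(B)$, and the time needed to compute conditional probabilities of bad events.

The next lemma is in the spirit of Harvey's discrepancy bound [9].

**Lemma 3 (sampling).** *Let $\theta>0$ be below a suitable absolute constant. Let $\xi_1,\dots,\xi_n$ be independent finite random variables, and let $Y_k=\sum_i f_{ki}(\xi_i)$ with $|f_{ki}|\le a_{ki}$. Suppose that*
$$a_{ki}\le\theta,\qquad \sum_i a_{ki}\le\theta^{-1/10},\qquad \sum_k a_{ki}\le\theta^{-10}.$$
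*Then an outcome with $|Y_k-\mathbb E Y_k|\le\theta^{1/10}$ for all $k$ can be found deterministically, in time polynomial in the input size and $1/\theta$.*

*Proof.* Round all values of the $f_{ki}$ towards zero to multiples of $\theta/n$. This changes each deviation by at most $2\theta$, and it removes the terms with $a_{ki}<\theta/n$.

A remaining term has *scale* $t$ if $2^{-t-1}<a_{ki}\le2^{-t}$. Thus $1/(2\theta)<2^t\le n/\theta$. For each $k$ and $t$, split the terms of $Y_k$ of scale $t$ into chunks of size $n_t=t\lceil\theta^{-1/2}\rceil$, leaving fewer than $n_t$ over. The leftover terms contribute at most $\sum_t2n_t2^{-t}=O(\theta^{1/2}\log(1/\theta))$ to the deviation.

Call a chunk bad if its sum deviates from its mean by more than $\frac14\theta^{1/5}n_t2^{-t}$. If no chunk is bad, the chunks contribute at most $\frac12\theta^{1/5}\sum_ia_{ki}\le\frac12\theta^{1/10}$, and the conclusion holds.

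By Hoeffding's inequality, a chunk of scale $t$ is bad with probability at most $2\exp(-t\theta^{-1/10}/32)\le2^{-42t}$. Give it $X=2^{-20t}$. A variable lies in at most $\theta^{-10}2^{t+1}\le2^{11(t+1)}$ chunks of scale $t$, so the $X$-values of all its chunks sum to at most $\theta$. Hence $X'\ge2^{-20t}e^{-2\theta n_t}\ge2^{-21t}$, and the local lemma applies.

Finally, $1/X'\le(n/\theta)^{21}$. Conditional probabilities can be computed by dynamic programming over multiples of $\theta/n$. ∎

Later we use a small parameter $\tau$. The notation $O(\cdot)$ and $o(1)$ then refers to $\tau\to0$, uniformly over all instances. Call a nonnegative matrix *sparse* if its entries are $O(\tau)$, its row sums are $O(1)$, and its column sums are $O(\tau^{-3})$. For a sparse matrix, Lemma 3 gives deviations $O(\tau^{1/10})$.

**Lemma 4 (rounding).** *Let $x$ be a fractional matching in a bipartite graph, and let $(a_{kv})$ be a sparse matrix with columns indexed by the vertices. One can find a matching $M$ in the support of $x$ that covers all $v$ with $x(v)=1$ and satisfies*
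$$\sum_{v\in V(M)}a_{kv}=\sum_v a_{kv}\,x(v)+o(1)\qquad\text{for all }k.$$

*Proof.* We round one bit at a time along paths and cycles, as in dependent rounding [7]. Let $h=\lceil\log_2(1/\tau)\rceil$. By (M1), round $2^hx$ to integer weights $y$. Replacing $x$ by $2^{-h}y$ changes each sum by $O(\tau)$.

Decompose the edges of odd weight into cycles and paths, so that each vertex with $y(v)$ odd ends exactly one path and no other vertex ends a path. Add $+1$ and $-1$ alternately along each cycle and path, using an independent random initial sign for each path.

All edge weights become even. An even vertex sum is unchanged, and an odd one changes by $\pm1$ with mean zero. So vertex sums stay at most $2^h$, and those equal to $2^h$ remain so. Each sign affects only two vertex sums. Lemma 3 therefore gives signs for which every $\sum_va_{kv}2^{-h}y(v)$ changes by $O(\tau^{1/10})$.

Halve $y$, decrease $h$ by one, and repeat until $h=0$. The total error is $O(\tau^{1/10}\log(1/\tau))$. ∎

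## 3. Very short operations

The next lemma realizes a fractional matching by a schedule, even when the lengths range over arbitrarily many scales. Refining time repeatedly with the local lemma is an idea of Leighton, Maggs and Rao [10].

**Lemma 5.** *There is an absolute integer $K_0\ge1000$ such that the following holds for all integers $K\ge K_0$ and all $r>0$. Let $x$ be a fractional matching such that every edge in its support satisfies*
$$p_e\le rK^{-100},\qquad x_e\le \frac{p_e}{Kr}.$$
*One can find a partial schedule of these edges, inside an interval of length $r$, in which each $v$ is busy for time at least $(x(v)-6/K)\,r$.*

*Proof.* Scale so that $r=1$. If $K\ge|V|$, then $x(v)\le6/K$ and the empty schedule works. Otherwise assume, by downward induction, that the lemma holds for $K^2$.

Put $b=K^{-14}$. Class $0$ consists of the edges with $p_e\le bK^{-200}$. Divide the other edges into classes $j\ge1$ with $\ell_j/(1+1/K)<p_e\le\ell_j\le K^{-100}$. For large $K_0$ there are at most $K^2$ classes in all. Divide the time interval into $K^{10}$ *rounds*, each consisting of $K^4$ *blocks* of length $b$.

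Consider a round. Let $\bar x$ be the restriction of $x$ to the edges not scheduled in earlier rounds. The scheduled edges at $v$ have total length at most 1, so $\bar x(v)\ge x(v)-1/K$. Let $\bar x_j(v)$ be the part of $\bar x(v)$ in class $j$, and set
$$q_j(v)=K^{-4}\bigl(\lfloor (K^4-K^2)\,\bar x_j(v)\rfloor+1\bigr).$$
Then $\sum_jq_j(v)\le1$, $q_j(v)\ge K^{-4}$, and $q_j(v)\ge(1-K^{-2})\bar x_j(v)$.

For each $v$, choose disjoint sets $Q_j(v)\subseteq\mathbb Z_{K^4}$ of sizes $K^4q_j(v)$, and an independent uniform shift $\xi_v\in\mathbb Z_{K^4}$. Say that $v$ has *mode* $j$ in block $t$ if $\xi_v+t\in Q_j(v)$. Apply Lemma 3, with $\theta=K^{-60}$, to the sums
$$\sum_{\substack{uv\text{ in class }j\\ u\text{ has mode }j\text{ in block }t}}\frac{\bar x_{uv}}{q_j(u)},$$
indexed by $(v,j,t)$. The entries are at most $K^{-97}$, the row sums at most $K^4$, and the column sums at most $K^8$. We obtain shifts for which every such sum is within $K^{-6}$ of $\bar x_j(v)$.

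In a given block, put
$$y_{uv}=\Bigl(1-\frac1K\Bigr)\frac{\bar x_{uv}}{q_j(u)q_j(v)}$$
if $uv$ is in class $j$ and both ends have mode $j$. Put $y_{uv}=0$ otherwise. Then $y_e\le K^7p_e$, and a vertex of mode $j$ satisfies
$$\Bigl(1-\frac1K\Bigr)\frac{\bar x_j(v)-K^{-6}}{q_j(v)}\le y(v)\le1. \tag{1}$$
Obtain $y'$ from $y$ by deleting the edges scheduled earlier in this round. Their total length at a vertex is at most $K^{-10}$, so $y'(v)\ge y(v)-K^{-3}$.

Different modes use disjoint vertex sets in the block, so we schedule them separately.

- For mode $0$, apply the induction hypothesis with $K^2$ and interval length $b$. It applies because $y'_e\le K^7p_e\le p_e/(K^2b)$.
- For mode $j\ge1$, put $k=\lfloor b/\ell_j\rfloor$. Since $ky'_e\le bK^7\le1$, we can apply (M3) to $ky'$. Run the $k$ matchings in consecutive slots of length $\ell_j$. Vertex $v$ receives at least $by'(v)/\ell_j-2$ edges.

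In both cases $v$ is busy for at least $(y'(v)-2/K)b\ge(y(v)-3/K)b$.

Vertex $v$ has mode $j$ in exactly a $q_j(v)$ fraction of the blocks. By (1), the fraction of the round in which it is busy is at least
$$(1-1/K)\bar x(v)-K^{-4}-3/K\ \ge\ x(v)-6/K .$$

The recursion squares $K$ and stops once $K\ge|V|$. So it treats $O(|V|^{28})$ blocks and runs in polynomial time. ∎

**Proof of Theorem 2.** Let $K=\lfloor(\Lambda/p_{\max})^{1/102}\rfloor\le|V|$. If $K<K_0$, use the greedy algorithm.

Otherwise maintain an upper bound $\lambda$ on the remaining loads, starting with $\lambda=\Lambda$. While $\lambda\ge\Lambda/K$, apply Lemma 5 to the remaining edges with $r=\lambda/K$ and $x=p/\lambda$. Afterwards every load is at most $\lambda-(1-6/K)r$, which we take as the new $\lambda$.

There are $O(K\log K)$ such steps, of total duration at most $\Lambda/(1-6/K)$. Greedy schedules the rest in time $2\Lambda/K$. The makespan is $(1+O(1/K))\Lambda$. ∎

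## 4. Completing a schedule from the middle

Scale so that $\Lambda=1$. We may assume that $p(v)=1$ for every $v$. Indeed, add a copy of the graph with the two sides exchanged, and join each $v$ with $p(v)<1$ to its copy by an edge of length $1-p(v)$.

Let $\tau>0$ be a small rational constant, and put $H=1-\tau/200$. We schedule inside $[-H,H]$. Define the right, left and initial *windows*
$$\mathsf R=[0,\tau],\qquad \mathsf L=[-\tau,0],\qquad \mathsf I=[-H,-H+0.1\tau].$$
Their union $\Omega$ has measure $2.1\tau$.

**Proposition 6.** *If $\tau$ is a sufficiently small absolute constant, one can find a partial schedule inside $[-H,H]$ such that every scheduled interval meets $\Omega$, and every vertex is busy for at least $1.06\tau$ within $\Omega$.*

**Proof of Theorem 1 from Proposition 6.** The set $[-H,H]\setminus\Omega$ consists of two gaps. Every scheduled interval meets $\Omega$, so in each gap the idle times of a vertex $v$ form an interval $I_v$, possibly empty.

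Sweep the right gap forwards. Start an unscheduled edge $uv$ whenever both ends are idle and it fits inside $I_u\cap I_v$. This need only be checked at the beginnings of the intervals $I_v$ and at completion times. Then do the same in the left gap with time reversed.

Suppose that an edge $e=uv$ remains unscheduled. In each gap, $u$ and $v$ can both be idle only during the last $p_e$ time units of $I_u\cap I_v$, in the direction of the sweep. Also, each of them is busy for at most $1-p_e-1.06\tau$ in the two gaps together. Therefore
$$2H-2.1\tau\le2(1-p_e-1.06\tau)+2p_e .$$
This gives $2H\le2-0.02\tau$, a contradiction. So all edges are scheduled, and Theorem 1 holds with $\delta=\tau/100$. ∎

It remains to prove Proposition 6. Fix the constants
$$K=K_0,\qquad N=100K^{100},\qquad \rho=3N+2,\qquad \zeta=\frac1{100\rho},\qquad \beta=\frac{\zeta}{10^4},\qquad \sigma=\beta^2 .$$

An edge is *long* if $p_e\ge2\tau$, and *short* otherwise. A short edge is *fine* if $p_e\le\tau/N$, and *medium* otherwise.

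From now on, class $0$ consists of the fine edges. The medium edges form classes $j=1,\dots,J$, defined by $\ell_j/1.01<p_e\le\ell_j$, where $\ell_j=2\tau\cdot1.01^{1-j}$ and $J=\lceil\log_{1.01}(2N)\rceil$. Put $\varphi=\beta/(2J+2)$. Neither $J$ nor $\varphi$ depends on $\tau$. We write $x_j(v)$ for the part of $x(v)$ in class $j$.

## 5. The long edges

The next lemma decides which vertices will be kept busy by long edges. It gives the remaining vertices $U$ a fractional plan that uses short edges. The pairs and two-armed hubs in its statement resemble the $\{P_2,P_5\}$-factors of Egawa and Furuya [4].

**Lemma 7.** *For small $\tau$, one can find a partition of $V$ into a set $U$, two-element sets called* pairs, *and single vertices called* hubs, *together with weights $x$ and $g$, such that the following hold.*

**(a)** *The two vertices of a pair are joined by a long edge. Each hub has two or three* arms: *distinct pairs, each joined to the hub by a long edge. No pair is an arm of two hubs.*

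*Call a vertex* available *unless it lies in an arm or is a two-armed hub.*

**(b)** *$x$ is a fractional matching on the short edges inside $U$. Each $x_j(v)$ is either $0$ or at least $\varphi$.*

**(c)** *For each $v\in U$, $(g_{vw})_w$ is a probability distribution on short edges from $v$ to available vertices. It is supported on one of three kinds of edges:*

- *(F) fine edges;*
- *(P) medium edges to vertices in pairs;*
- *(O) medium edges to other vertices.*

**(d)** *$\sum_{v\in U}(1-x(v))\,g_{vw}\le\zeta$ for every $w$.*

**(e)** *$x_{vw}$ and $g_{vw}$ are $O(p_{vw})$.*

*Proof.* Let $s(v)$ be the total length of the short edges at $v$. Call $v$ *needy* if $s(v)\le\sigma$, and *flexible* if $s(v)\ge0.1$.

**Step 1: a forest.** Start with the weights $p$ on the long edges. Shift weight alternately around cycles until the support is a forest. This gives weights $f$ with $f(v)=1-s(v)$. Root each tree. The forest stays fixed from now on, and its degrees are at most $1/(2\tau)$.

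A non-flexible vertex is *thin* in either of two cases:

- *type 1:* it has no child;
- *type 2:* it has exactly one child, and that child has a child of type 1.

A type 1 vertex has a parent edge of weight greater than $0.9$. Hence a type 2 vertex has a child edge of weight less than $0.1$, and so a parent edge of weight greater than $0.8$. In particular, the parent edges of thin vertices form a matching.

For each type 1 vertex $u$, raise its parent edge by $\min(\sigma,1-f(u))$. Lower the other edges at the parent, by at most this amount in total, to keep a fractional matching. Then do the same for each type 2 vertex $u$, with the amount $\min(2\sigma,1-f(u))$ computed from the current weights. Call the result $f'$.

Each edge loses at most $4\sigma$, and each vertex gains at most $2\sigma$. A type 1 vertex loses nothing. A type 2 vertex loses at most $\sigma$, and only in the first pass. So every thin vertex satisfies $f'(u)\ge\min(1,1-s(u)+\sigma)$.

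**Step 2: triggers.** Put $\pi(v)=0$ for needy $v$, and $\pi(v)=\min(s(v),1-f'(v))$ otherwise. In both cases,
$$s(v)-2\sigma\le\pi(v)\le s(v).$$
The remainder $1-f'(v)-\pi(v)$ is nonnegative, and it is zero for thin $v$. If $v$ has $k$ children, it is at most $\sigma+4\sigma(k+1)\le9\sigma\max(1,k)$.

Attach $\max(1,k)$ auxiliary leaves, called *triggers*, to each vertex $v$ with positive remainder. Divide the remainder equally among their edges. Now $v$ has total weight $1-\pi(v)$, and each trigger has weight at most $9\sigma$. Triggers do not count as children.

Order the children of $v$ cyclically as $w_1,\dots,w_k$. The $i$th trigger *designates* $w_i,w_{i+1},w_{i+2}$, or all the children if $k\le3$.

For a trigger $d$ of $v$, let $D(d)$ consist of its designated children and their descendants up to three levels further down. Include $v$ itself if $k\le2$. Then $|D(d)|=O(\tau^{-3})$, and each vertex belongs to at most $4\cdot3+2=14$ of these sets.

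**Step 3: rounding.** In the rest of this proof, $p_{vw}$ is read as $0$ unless $vw$ is a short edge. Put $a_{vd}=\max_{w\in D(d)}p_{vw}$, so that $\sum_da_{vd}\le14s(v)$.

Apply Lemma 4 to the forest with its triggers. Use three rows for each $v\in V$:

- the entries $p_{vw}/s(w)$ over non-needy $w$;
- the same entries over $w$ with $s(w)\ge\beta$;
- the entries $a_{vd}$ over triggers $d$.

This matrix is sparse. Let $M$ be the resulting matching, and let $U_0\subseteq V$ be the set of uncovered vertices. No needy vertex lies in $U_0$. For all $v\in V$ we have
$$\sum_{w\in U_0}\frac{p_{vw}}{s(w)}\le s(v)+o(1),\tag{2}$$
$$\sum_{w\in U_0,\ s(w)\ge\beta}\frac{p_{vw}}{s(w)}\ge(1-2\beta)\sum_{w:\ s(w)\ge\beta}p_{vw}-o(1),\tag{3}$$
$$\sum_{d\in V(M)}a_{vd}\le126\,\sigma s(v)+o(1).\tag{4}$$

**Step 4: repairs.** Start with $U=U_0$, and take the forest edges of $M$ as pairs. The remaining vertices are matched to triggers; call them *displaced*. None of them is thin.

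Process the displaced vertices from the roots downwards, skipping any that has been paired in the meantime. For a displaced vertex $u$, consider the children designated by its matched trigger, and apply the first rule that fits.

1. If a designated child $w$ is in no pair, make $uw$ a pair.
2. If there are at least two designated children, make $u$ a hub whose arms are their pairs.
3. If $u$ is flexible, put it in $U$.
4. Otherwise, since $u$ is not thin, it has exactly one child $w$, and $w$ is paired with a child $u'$ that is not of type 1. Replace the pair $wu'$ by $uw$. Then:
   - If $u'$ is flexible, put it in $U$.
   - If not, $u'$ has a child $w'$. If $w'$ is in no pair, make $u'w'$ a pair. Otherwise make $u'$ a hub whose two arms are $wu$ and the pair containing $w'$.

A vertex that becomes paired is removed from $U$.

A repair descends from $u$ only through pairs of $M$. So it cannot affect a proper descendant of a displaced vertex below $u$. It follows that no vertex takes part in two repairs, and we obtain a partition satisfying (a).

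Call a vertex *touched* if it lies in $D(d)$ and is paired, put in $U$, made a hub, or included in an arm by the repair for the trigger $d$. Each repair touches at most six vertices. By (4),
$$\sum_{w\text{ touched}}p_{vw}\le756\,\sigma s(v)+o(1).\tag{5}$$
For non-needy $v$, the right side is at most $800\sigma s(v)$.

The rules show that all unavailable vertices are touched. So are all vertices of $U_0\setminus U$ and of $U\setminus U_0$. The vertices of $U\setminus U_0$ are flexible, so $U$ contains no needy vertex.

**Step 5: weights.** Let $U'=U\cap U_0$. On short edges inside $U'$ put
$$x_{vw}=(1-\sigma)\frac{p_{vw}}{s(v)s(w)},$$
and put $x=0$ elsewhere. By (2), this is a fractional matching for small $\tau$.

For $v\in U'$ let $h(v)=\sum_{w:\,s(w)<\beta}p_{vw}/s(v)$. By (3) and (5),
$$x(v)\ge(1-\sigma)\bigl[(1-2\beta)(1-h(v))-800\beta-o(1)\bigr]\ge1-h(v)-810\beta .$$

For $v\in U$ and available $w$, define directed weights
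$$z_{vw}=\begin{cases}\dfrac{p_{vw}}{s(v)}\bigl(\mathbf 1[s(w)<\beta]+1000\beta\bigr),&v\in U',\\[2mm] 20\,p_{vw},&v\in U\setminus U'.\end{cases}$$
Write $z^+(v)=\sum_wz_{vw}$ and $z^-(w)=\sum_vz_{vw}$.

By (5), we have $z^+(v)\ge h(v)+900\beta$ on $U'$, and $z^+(v)\ge2(1-800\sigma)$ on $U\setminus U'$. Hence
$$z^+(v)\ge1-x(v)+\beta\qquad(v\in U).$$
Applying (2) and (5) at the vertex $w$ gives
$$z^-(w)\le\beta+1000\beta+20\cdot756\,\sigma+o(1)\le1002\beta .$$

**Step 6: closure.** While some $v$ and $j$ have $0<x_j(v)<\varphi$, do the following for every class $j$ edge $uv$ in the support of $x$: add $x_{uv}$ to $z_{uv}$, directed towards $v$, and set $x_{uv}=0$.

Each $(v,j)$ is treated at most once. The operation lowers $x(v)+z^+(v)$ by less than $\varphi$ and raises $z^-(v)$ by less than $\varphi$. It changes neither quantity at any other vertex. At the end, (b) holds, and
$$z^+(v)\ge1-x(v)+\beta/2,\qquad z^-(w)\le1003\beta .$$

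For each $v\in U$, one of the kinds (F), (P), (O) carries at least a third of $z^+(v)$. Restrict $(z_{vw})_w$ to that kind and normalize it to obtain $(g_{vw})_w$. This gives (c).

Since $g_{vw}\le3z_{vw}/z^+(v)$, the sum in (d) is at most $3009\beta\le\zeta$. Property (e) follows from $s(v)>\sigma$ and $z^+(v)\ge\beta/2$ on $U$. ∎

## 6. Filling the windows

We now prove Proposition 6, using the structure from Lemma 7.

### 6.1 Modes and roles

Make the following independent random choices.

- Each $v\in U$ becomes a *peer of class $j$* with probability $x_j(v)$, for $0\le j\le J$. With the remaining probability $1-x(v)$ it becomes a *guest*. A guest is an F-, P- or O-guest according to its kind in (c).
- Each available vertex receives one of $\rho$ *roles*, uniformly at random. The two vertices of a pair share one choice. The roles are $(S,i)$ with $S\in\{\mathsf L,\mathsf R,\mathsf I\}$ and $1\le i\le N$, together with $(\mathsf L,0)$ and $(\mathsf R,0)$.

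The window $S$ in a vertex's role is its *open window*, in which it helps to keep other vertices busy. Let $\kappa_S\ge\frac12$ be the probability that the open window is not $S$.

By Lemma 3, we can fix the choices so that the four estimates below hold. For all $v,j$ with $x_j(v)>0$, all windows $S$ and all roles $\omega$,
$$\sum_{\substack{w:\ vw\text{ in class }j,\ w\text{ a peer of class }j,\\ S\text{ not open at }w}}\frac{x_{vw}}{\kappa_S\,x_j(v)\,x_j(w)}=1+o(1),\tag{6}$$
$$\sum_{w:\ vw\text{ in class }j,\ w\text{ has role }\omega}\frac{\rho\,x_{vw}}{x_j(v)}=1+o(1).\tag{7}$$
For all $v\in U$ and all roles $\omega$,
$$\sum_{w\text{ has role }\omega}\rho\,g_{vw}=1+o(1).\tag{8}$$
For all available $w$,
$$\sum_{v\text{ a guest}}g_{vw}\le\zeta+o(1).\tag{9}$$

Indeed, the sums in (6)–(8) have mean 1, and the sum in (9) has mean at most $\zeta$ by (d). Every term is $O(p_{vw})$ by (b) and (e), and it depends on the choices of one vertex or one pair. There are $O(1)$ sums per vertex, so the matrix is sparse.

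Assign the arms of each hub to distinct windows, using $\mathsf L$ and $\mathsf R$ if there are only two arms. The assigned window is the open window of that arm. The open window of a two-armed hub is $\mathsf I$. Arms and two-armed hubs have no role.

### 6.2 Choosing medium edges

Treat the roles $(S,i)$ with $i\ge1$ one at a time. The *hosts* are the vertices with role $(S,i)$. The *clients* are:

- all P-guests;
- the O-guests and the peers of classes $j\ge1$ whose open window is not $S$.

**Claim.** *Each client can be given an edge, not chosen for an earlier role, as follows. A guest $v$ gets an edge $vw$ to a host, with $g_{vw}>0$. A peer of class $j$ gets a class $j$ edge, which either goes to a host in $U$ or is shared with another client that is a peer of class $j$. Each host is used as a host at most once.*

*Proof.* Form an auxiliary bipartite graph with a node for each client and a separate node for each host. Delete the edges chosen earlier. There are at most $3N+1$ of them at each vertex, so (6)–(8) still hold.

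Put $\gamma=\varphi/(10\rho)$. Between peer clients, use $1-\gamma$ times the terms of (6) as edge weights; these are symmetric in $v$ and $w$. Each peer client then lacks between $0$ and $2\gamma$ of weight 1. Distribute the missing weight over hosts in proportion to the terms of (7). For each guest client, distribute weight 1 over hosts in proportion to the terms of (8).

By (b) and (9), a host receives total weight at most
$$4\gamma\rho/\varphi+2\rho(\zeta+o(1))<1 .$$
So we have a fractional matching that saturates all clients, and (M2) gives a matching that covers them.

No original edge is chosen twice in this matching. For that to happen, both its ends would be clients and hosts, and hence P-guests. But P-guests use only hosts in pairs. ∎

A vertex that is a client for window $S$ now has $N$ *own edges* for $S$, each longer than $\tau/N$. A hub's own edge for $S$ is the long edge to the arm assigned to $S$.

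### 6.3 Placing medium and long edges

We measure positions in units of $\tau$. Position $t$ means time $t\tau$ in $\mathsf R$, time $-t\tau$ in $\mathsf L$, and time $-H+t\tau$ in $\mathsf I$. An edge *placed at* position $t$ occupies the positions from $t$ to $t+p_e/\tau$, and it may extend beyond the window.

To *fill from $a$ to $b$* means to place own edges back to back, starting at position $a$ and stopping as soon as position $b$ is reached. Nothing is placed if $a\ge b$. Put $t_{\mathsf L}=t_{\mathsf R}=0.98$ and $t_{\mathsf I}=0.1$.

Apply the following rules in order. Chosen edges that are not placed remain unscheduled.

1. **Pairs.** If the open window is $\mathsf R$, the pair's long edge ends at time $0.06\tau$. Otherwise it starts at time $-0.06\tau$.
2. **Peers of class $j\ge1$.** In each non-open window $S$, place the edge for $(S,i)$ at position $(i-1)\ell_j/\tau$, provided that this is less than $t_S$. The two ends of a shared edge agree on its position.
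3. **O-guests.** Fill each non-open window $S$ from $0$ to $t_S$.
4. **P-guests and hubs.**
   - Fill each non-open window among $\mathsf L,\mathsf R$ from $0.06$ to $1$.
   - If $\mathsf I$ is not open, fill it from $0$ to $0.1$.
   - If the open window is $\mathsf L$ or $\mathsf R$, fill it from $a$ to $1$. Here $a$ is the maximum of $0.98$ and the end position of the placed edge that the vertex hosts, if there is one.

A host outside a pair serves only a peer or an O-guest. So the hosted edge in rule 4 has already been placed by rule 2 or 3, at a position below $0.98$.

**Edges placed for the same window do not conflict.** A vertex's own edges are disjoint by construction. It hosts at most one edge, and only in its open window. The only own edges in an open window come from rule 4, and they follow the hosted edge.

A vertex in a pair receives at most one edge besides the pair's edge, and it comes from a P-guest or a hub. If that edge is placed for $\mathsf L$ or $\mathsf R$, it is at a position at least $0.06$ in the pair's open window. So it avoids the pair's edge.

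**There are no other conflicts, and everything lies in $[-H,H]$.** A pair's edge reaches at most $1-0.06\tau<H$ from time 0.

Every other placed edge has length at most $1-2\tau$, since it is short or its hub has another long edge. Such an edge, if placed for $\mathsf L$ or $\mathsf R$, stays on that side of time 0 and within distance $1-\tau<H$ of it. If placed for $\mathsf I$, it ends before time $-\tau$.

It remains to compare an edge placed for $\mathsf I$ with an adjacent edge that extends to the left from the middle.

- At a vertex of $U$, both edges are short, so they are far apart.
- At a vertex of a pair, the open window would be $\mathsf I$. Then the only other edge is the pair's edge, which starts at time $-0.06\tau$.
- A two-armed hub has no edge placed for $\mathsf I$.
- At a three-armed hub, the two edges have total length at most $1-2\tau$, because of the hub's long edge for $\mathsf R$. Their positions add at most $1.1\tau$. Since $1-0.9\tau<H$, they are disjoint.

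**Busy time.** The rules give the following lower bounds on the busy time in $\Omega$, in units of $\tau$.

| Vertex | Busy time |
|---|---|
| Vertex of a pair | $1+0.06$ |
| Peer of class $j\ge1$ | $(0.98+0.1)/1.01$ |
| O-guest | $0.98+0.1$ |
| P-guest or hub with $\mathsf I$ open | $0.94+0.94$ |
| P-guest or hub with $\mathsf L$ or $\mathsf R$ open | $0.94+0.1+0.02$ |

For the second row, each edge occupies at least the first $1/1.01$ of its slot. For the last row, the hosted edge and the own edges together cover positions $0.98$ to $1$ of the open window. Every entry is at least $1.06$.

### 6.4 Placing fine edges

Only the peers of class $0$ and the F-guests remain. So far, each of them has at most one scheduled edge, a medium edge hosted in its open window.

Divide the windows into 210 *cells* of length $r=\tau/100$. The 184 cells between positions $0.06$ and $0.98$ of $\mathsf L$ and $\mathsf R$ are *inner*. Process the cells one at a time. For a cell in window $S$, add up the following weights on fine edges.

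- Between class $0$ peers whose open window is not $S$, use $0.995$ times the terms of (6).
- If the cell is inner, use weight $0.9\rho\,g_{vw}$ for each F-guest $v$ that is idle throughout the cell and each $w$ with role $(S,0)$.

All vertices involved are idle throughout the cell. For vertices with role $(S,0)$, this follows from rules 1–4, because they host no medium edge.

A participating peer has total weight $0.995+o(1)$ by (6), and it does not have role $(S,0)$. A participating guest sends weight $0.9+o(1)$ by (8). A vertex with role $(S,0)$ receives weight at most $0.01+o(1)$ by (9). So these weights form a fractional matching.

Delete the fine edges used in earlier cells. Their total length at a vertex is at most $2.1\tau$, and all weights are $O(p_e)$. So vertex sums drop by only $O(\tau)$.

For small $\tau$, each weight is at most $p_e/(Kr)$. Fine edges also satisfy $p_e\le rK^{-100}$. We can therefore apply Lemma 5 in the cell. Since $K\ge1000$, participating peers are busy for at least 98% of the cell, and participating guests for at least 80%.

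A peer of class $0$ participates in every cell of two windows. Its busy time is at least $0.98\cdot1.1\tau>1.06\tau$.

For an F-guest, the hosted medium edge partly covers at most two inner cells. In every other inner cell, the guest either participates or is busy throughout. Its busy time is at least $0.8\cdot1.82\tau>1.06\tau$.

Every scheduled edge meets $\Omega$. We imposed finitely many smallness conditions on $\tau$, all independent of the instance, and every step runs in deterministic polynomial time. This proves Proposition 6, and hence Theorem 1. ∎

## References

1. I. Bárány and T. Fiala. Nearly optimum solution of multimachine scheduling problems (in Hungarian). *Szigma* 15 (1982), 177–191.
2. K. Chandrasekaran, N. Goyal and B. Haeupler. Deterministic algorithms for the Lovász Local Lemma. arXiv:0908.0375.
3. M. Cherniavskii, M. Koshelev, A. Kupavskii, S. Moiseev, F. Ozhegov and A. Shekhovtsov. Closing Open Shop up to constant factors. arXiv:2611.38982 (2026).
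4. Y. Egawa and M. Furuya. The existence of a path-factor without small odd paths. *Electron. J. Combin.* 25 (2018).
5. C. E. J. Eggermont, A. Schrijver and G. J. Woeginger. Analysis of multi-stage open shop processing systems. arXiv preprint, February 2011.
6. T. Fiala. An algorithm for the open-shop problem. *Math. Oper. Res.* 8 (1983), 100–109.
7. R. Gandhi, S. Khuller, S. Parthasarathy and A. Srinivasan. Dependent rounding and its applications to approximation algorithms. *J. ACM* 53 (2006), 324–360.
8. T. Gonzalez and S. Sahni. Open shop scheduling to minimize finish time. *J. ACM* 23 (1976), 665–679.
9. N. J. A. Harvey. A note on the discrepancy of matrices with bounded row and column sums. *Discrete Math.* 338 (2015).
10. F. T. Leighton, B. M. Maggs and S. B. Rao. Packet routing and job-shop scheduling in O(congestion + dilation) steps. *Combinatorica* 14 (1994), 167–186.
11. P. Schuurman and G. J. Woeginger. Polynomial time approximation algorithms for machine scheduling: ten open problems. *J. Scheduling* 2 (1999), 203–213.
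12. S. V. Sevastianov and G. J. Woeginger. Makespan minimization in open shops: a polynomial time approximation scheme. *Math. Program.* 82 (1998), 191–198.
13. D. P. Williamson, L. A. Hall, J. A. Hoogeveen, C. A. J. Hurkens, J. K. Lenstra, S. V. Sevastianov and D. B. Shmoys. Short shop schedules. *Oper. Res.* 45 (1997), 288–294.
14. G. J. Woeginger. The open shop scheduling problem. *STACS 2018*, LIPIcs 96, 4:1–4:12.
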